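# Simple Lattices in Buildings of Type $\tilde G_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime power $q\geq 3$, we construct infinitely many exotic affine buildings of type $\tilde G_2$ and order $q$ which admit a uniform lattice that is a simple group. These groups are pairwise not quasi-isometric. To our knowledge, no uniform lattice in a building of this type was previously known to be non-residually finite.

The construction starts from an arithmetic lattice in a $p$-adic group of type $G_2$ and changes the twist elements of its quotient complex of groups at six vertices. The same method embeds any torsion-free uniform lattice in a product of two trees into a lattice in a $\tilde G_2$-building.

## 1 Introduction

Locally finite, thick, irreducible affine buildings of dimension at least three come from algebraic groups over local fields. In dimension two there are three types, $\tilde A_2$, $\tilde C_2$ and $\tilde G_2$. In each of them, the classical buildings are accompanied by others, which are called *exotic*.

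A *uniform lattice* in a building is a group of automorphisms acting cocompactly with finite stabilisers. Arithmetic lattices are linear and hence residually finite. Lattices in exotic buildings are conjectured to be virtually simple, see [BCL19, Conjecture 1.5] for type $\tilde A_2$ and [LW26, Conjecture B] for all three types.

Lécureux and Witzel [LW26] proved the normal subgroup theorem for these lattices. What remains, for a given lattice, is to show that it is not residually finite. Titz Mite and Witzel [TW25] achieved this for five lattices of type $\tilde C_2$. In type $\tilde G_2$ there is an additional difficulty, since hardly any exotic buildings with uniform lattices are known. We show that simple lattices of this type exist, and that there are infinitely many for each order $q\geq3$.

**The structure of this paper.** Section 2 states the results and compares them with earlier work. Section 3 introduces a surgery for complexes of groups. In Section 4 we construct the non-residually finite group which will be inserted by this surgery, and in Section 5 the arithmetic lattice which will receive it. The proofs are completed in Section 6. Section 7 lists some remaining questions.

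## 2 Main results

A building has *order* $q$ if every panel lies in $q+1$ chambers.

**Theorem 6.4 (Simple lattices).** *For every prime power $q\geq 3$, there are infinitely many pairwise non-isomorphic exotic buildings of type $\tilde G_2$ and order $q$ which admit a simple uniform lattice. These lattices are pairwise not quasi-isometric.*

These groups are finitely presented CAT(0) groups, and they have property (T) by [Opp25]. The buildings can be chosen to contain arbitrarily large balls of the classical building of $G_2(K)$, where $K$ is any given $p$-adic field with residue field $\mathbb F_q$.

**Theorem 6.5 (Prescribed subgroups).** *Let $\Theta\leq \operatorname{Aut}(T_1)\times\operatorname{Aut}(T_2)$ be a torsion-free uniform lattice in a product of two locally finite trees. For every sufficiently large prime power $q$, the group $\Theta$ embeds into a virtually simple uniform lattice in a building of type $\tilde G_2$ and order $q$.*

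The method does not cover $q=2$, and it does not prove the conjecture for all exotic lattices.

**Details.** We use an idea from Essert's construction of panel-regular lattices in [Ess10, Chapter 10]. Suppose that a vertex group acts regularly on the points and on the lines of a generalised polygon. The polygon is then encoded in the twist elements at that vertex. These elements can be distributed among the adjacent triangles in any order without changing any link.

Essert notes that a version of his construction in type $\tilde G_2$ would need Singer hexagons, of which none are known. We avoid them by applying his idea at only a few vertices, whose links are complete bipartite graphs. The rest of the complex, including all hexagons, is supplied by an arithmetic lattice.

The chosen vertices lie in a product of two trees inside the classical building. After the twist elements have been reordered, this part of the complex carries two copies of an irreducible lattice in a product of trees, amalgamated along a non-separable subgroup. Such an amalgam is not residually finite.

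**Previous constructions.** Singer groups were used to construct lattices by Ronan [Ron84] and Kantor [Kan86]. Essert's lattices of type $\tilde A_2$ were studied further by Witzel [Wit17]. Other infinite families of exotic $\tilde A_2$-lattices appear in [BCL19] and [Lou24]. In all of these families, the order tends to infinity. A cut-and-paste construction of an exotic $\tilde A_2$-building is due to Barré [Bar00].

The only exotic $\tilde G_2$-building with a uniform lattice that we know from the literature has order 5. It covers Kantor's geometry for the Lyons group [Kan81].

The closest earlier result is [TW25], from which we take the strategy of obtaining non-residual finiteness from a product of trees inside the building. The examples there have type $\tilde C_2$ and order 2 or 3, and were found by computer search. Non-residually finite lattices in products of trees go back to Wise [Wis96] and to Burger and Mozes [BM00]. Our doubling argument is Wise's.

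## 3 Complexes of groups with Singer vertices

All complexes are connected, locally finite, two-dimensional and piecewise Euclidean. Their vertices have types, the vertices of each polygon have distinct types, and all group actions preserve types.

For complexes of groups we follow [BH99, III.$\mathcal C$]. The underlying scwol has an arrow from each cell to each cell in its boundary. The twist elements are therefore indexed by flags consisting of a vertex $v$, an edge $e$ and a polygon $f$. We denote them by $g_{v,e,f}\in G_v$. The quotient complex of groups of an action is written $\Gamma\backslash\!\backslash X$.

### 3.1 Non-positive curvature

A complex of groups is *non-positively curved* if, in the local development at each vertex, the link has no cycle of length less than $2\pi$.

**Theorem 3.1 (III.$\mathcal C$.3.13 and III.$\mathcal C$.4.17 in [BH99]).** *A finite non-positively curved complex of groups is the quotient of a CAT(0) complex, its universal cover, by its fundamental group. The stabilisers are the local groups, and the links are those of the local developments.*

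We call a morphism of complexes of groups a *local isometry* if it maps cells isometrically onto cells, is injective on the local groups, and induces locally isometric embeddings of the local developments.

**Lemma 3.2.** *A local isometry of finite non-positively curved complexes of groups induces an isometric embedding of universal covers and an injection of fundamental groups.*

*Proof.* The morphism induces a homomorphism of fundamental groups and an equivariant map of universal covers. Near each cell, this map is the induced map of local developments. It is hence an isometric embedding by [BH99, II.4.14]. An element of the kernel therefore fixes every cell. So it lies in a local group, and is trivial. $\square$

### 3.2 Surgery

**Definition 3.3.** A vertex $v$ of a complex of groups is a *Singer vertex of order $n$* if the following hold.

- It lies in exactly two edges $e,e'$ and in exactly $n$ polygons, each containing both edges.
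- The local groups of these edges and polygons are trivial.
- The map $c(f)=g_{v,e,f}\,g_{v,e',f}^{-1}$ is a bijection from these polygons onto $G_v$.

Under the first two conditions, the link in the local development at $v$ has two copies of $G_v$ as its vertex set. It has an edge from $h$ to $h\,c(f)$ for every $h$ and every $f$. The third condition thus says exactly that this link is the complete bipartite graph $K_{n,n}$. This is the case of generalised 2-gons in [Ess10, Section 10.2].

In particular, suppose that a vertex $x\in X$ has link $K_{n,n}$ and that $\Gamma_x$ acts regularly on each side of it. Then $x$ projects to a Singer vertex of $\Gamma\backslash\!\backslash X$.

**Construction 3.4.** Let $\Gamma$ act cocompactly with finite stabilisers on a CAT(0) complex $X$. Let $W$ be a $\Gamma$-invariant set of vertices projecting to Singer vertices of order $n$.

For every $v\in\Gamma\backslash W$, choose an ordering $(e,e')$ of its two edges, a group $S_v$ of order $n$, and a bijection $c_v$ from the polygons at $v$ onto $S_v$. Replace $G_v$ by $S_v$ and set
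$$g_{v,e,f}=c_v(f),\qquad g_{v,e',f}=1.$$
We call this a *surgery along $W$*.

The result is a complex of groups: the polygons concerned have trivial groups, and there is no cocycle condition in dimension two. The link at $v$ is still $K_{n,n}$, and the other local developments are untouched. In all our applications the angles at $v$ are right angles, which we assume from now on. Theorem 3.1 then applies. We denote the new fundamental group by $\Gamma^c$ and the new universal cover by $X^c$.

**Proposition 3.5.** *Let $X$ be a building of type $\tilde G_2$ and order $q$, and let $W\neq\emptyset$. Then $X^c$ is a building of type $\tilde G_2$ and order $q$, and $\Gamma^c$ is a uniform lattice in it.*

*Proof.* The complex $X^c$ is CAT(0) and each of its edges lies in $q+1$ triangles. Its vertex links are those of $X$, so they are connected and have diameter $\pi$. By [CL01, Theorem 7.3], such a complex is an affine building or a product of trees. Since some links are generalised hexagons, it is a building of type $\tilde G_2$.

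The action is cocompact with finite stabilisers. It is faithful because the triangles at a Singer vertex have trivial stabilisers. $\square$

We will find subgroups of $\Gamma^c$ by restricting the surgery to convex subcomplexes.

**Proposition 3.6.** *Let $Q\subseteq X$ be a convex subcomplex on which a subgroup $\Sigma\leq\Gamma$ acts cocompactly. Assume that, for every $x\in Q\cap W$, the star of $x$ lies in $Q$ and $\Sigma_x=\Gamma_x$. Then the surgery pulls back to a surgery of $\Sigma\backslash\!\backslash Q$ along $Q\cap W$. The group $\Sigma^c$ embeds into $\Gamma^c$, and $Q^c$ embeds isometrically into $X^c$.*

*Proof.* The inclusion induces a morphism $\varphi:\Sigma\backslash\!\backslash Q\to\Gamma\backslash\!\backslash X$ over a map $\pi$ of scwols, see [BH99, III.$\mathcal C$.2.9]. It is a local isometry because $Q$ is convex. It consists of homomorphisms $\varphi_z$ and elements $\varphi(a)$ satisfying
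$$\operatorname{Ad}(\varphi(a))\psi_{\pi(a)}\varphi_{i(a)}=\varphi_{t(a)}\psi_a,\qquad
\varphi_{t(a)}(g_{a,b})\,\varphi(ab)=\varphi(a)\,\psi_{\pi(a)}(\varphi(b))\,g_{\pi(a),\pi(b)}.$$

Let $z$ be the image of a point of $Q\cap W$. By assumption, $z$ is a Singer vertex, and $\pi$ maps the cells at $z$ bijectively onto those at $\pi(z)$. Give $z$ the same new group and twist elements as $\pi(z)$. Redefine $\varphi_z$ to be the identity, and set $\varphi(a)=1$ whenever $t(a)=z$.

For $t(a)=z$, the first equation holds because $G_{i(a)}$ is trivial. The second holds because $\varphi(b)$ lies in a trivial group. The other equations involve none of the changed data.

We have thus obtained a morphism of the new complexes of groups. At each $z$ it induces an isomorphism of local developments, and elsewhere it induces the same map as before. Now apply Lemma 3.2. $\square$

## 4 Lattices in products of trees

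### 4.1 Singer squares

The following is the analogue for squares of Essert's complexes of type $\tilde A_2$.

**Construction 4.1.** Fix a set $J$ with $n\ge 2$ elements, groups $S_1,\dots,S_4$ and bijections $c_i:J\to S_i$. Take a cycle with vertices $v_1,\dots,v_4$ and edges $e_i=v_iv_{i+1}$, with indices modulo 4. Attach a square $f_j$ to this cycle for every $j\in J$.

Put $G_{v_i}=S_i$, let all other local groups be trivial, and set
$$g_{v_i,e_{i-1},f_j}=c_i(j),\qquad g_{v_i,e_i,f_j}=1.$$
We call this a *Singer square of order $n$*. We write $E$ for its fundamental group and put
$$V=\langle S_1,S_2\rangle,\qquad H=\langle S_2,S_3\rangle .$$
The *double* of the Singer square is the amalgam $E*_VE$.

**Proposition 4.2.** *We have*
$$E=\bigl\langle S_1,S_2,S_3,S_4\ \big|\ c_1(j)c_2(j)c_3(j)c_4(j)\text{ is independent of }j\in J\bigr\rangle .$$
*The universal cover is a product $T_1\times T_2$ of $n$-regular trees. There are vertices $t_i\in T_i$ such that $V$ is the stabiliser of $t_1$ and $H$ is the stabiliser of $t_2$.*

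*Proof.* The fundamental group is generated by the $S_i$ and by one element $k_a$ for each arrow. The relations are $k_ak_b=g_{a,b}k_{ab}$, together with $k_a=1$ on a maximal tree. Take the tree formed by the arrows $e_4\leftarrow f_j$ and by all arrows of the boundary cycle except $v_1\leftarrow e_4$. Elimination leaves only the relations
$$k_{v_1\leftarrow e_4}=c_1(j)c_2(j)c_3(j)c_4(j).$$

All links are $K_{n,n}$, so the universal cover is a product of trees. The group $E$ preserves types and hence the factors. A component of the preimage of $e_1$ is a fibre $\{t_1\}\times T_2$. Its stabiliser acts on it with a single edge as quotient. For the fibre through the base edge, the stabiliser is therefore generated by $S_1$ and $S_2$. The same argument for $e_2$ gives the claim about $H$. $\square$

A subgroup is *separable* if it is an intersection of subgroups of finite index. The next lemma is a known argument, compare [Wis96] and [CKRW20].

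**Lemma 4.3.** *If $V$ is separable in $E$, then any $v\in V$ and $h\in H$ have positive powers which commute.*

*Proof.* Let $A$ be a finite symmetric generating set of $E$. Since $T_1$ is locally finite, the group
$$V_0=V\cap\bigcap_{s\in A}sVs^{-1}$$
has finite index in $V$. It is separable, so there is a normal subgroup $N_0$ of finite index in $E$ such that $N=V\cap N_0$ lies in $V_0$. Then $s^{-1}Ns\subseteq N$ for all $s\in A$. Hence $N$ is normal in $E$.

After passing to a power, assume that $v\in N$. All conjugates $h^kvh^{-k}$ fix $t_1$ and move $t_2$ by the same distance. The action on $T_1\times T_2$ is proper, so two of them coincide. $\square$

### 4.2 A double which is not residually finite

**Situation.** Let $q\geq3$ be a prime power. Write $\bar\xi=\xi^q$ for $\xi\in\mathbb F_{q^2}$, and let $U=\{d:d\bar d=1\}$, a group of order $q+1$. Since $q\geq 3$, there is $\eta\in\mathbb F_{q^2}$ with $\eta\bar\eta\notin\{0,1\}$. Put
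$$m(d)=\frac{1+\eta d}{d+\bar\eta}\qquad(d\in U).$$
Numerator and denominator have the same non-zero norm, and the determinant $\eta\bar\eta-1$ is non-zero. So $m$ is a permutation of $U$.

Let $E_q$ be the group of the Singer square with $J=S_i=U$ and
$$c_1(d)=d,\qquad c_2(d)=m(d),\qquad c_3(d)=d^{-1},\qquad c_4(d)=m(d)^{-1}.$$
This choice is modelled on the quaternionic lattices of Stix and Vdovina [SV17]. We verify directly everything we need.

**Proposition 4.4.** *The subgroup $V$ is not separable in $E_q$.*

*Proof.* We construct a projective representation of $E_q$ and use it to contradict Lemma 4.3.

*Step 1.* Let $\mathcal K=\mathbb F_q(t)$ and consider the quaternion division algebra
$$\mathcal D=\mathbb F_{q^2}(t)\oplus\mathbb F_{q^2}(t)F,\qquad F^2=t,\qquad F\xi=\bar\xi F.$$
Put $x_\xi=1+\xi F$. For $d\in U$, choose $\lambda\in\mathbb F_{q^2}^\times$ with $\lambda/\bar\lambda=d$, and let $[d]$ be its class in $\mathcal D^\times/\mathcal K^\times$. The map $d\mapsto[d]$ is a homomorphism, and $[d]x_\xi[d]^{-1}=x_{d\xi}$.

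Writing $m=m(d)$, we have
$$x_1x_{d\eta}=1+(1+d\eta)F+\bar d\bar\eta\,t=x_{m\bar\eta}\,x_{md}.$$
In $\mathcal D^\times/\mathcal K^\times$, this becomes
$$x_1[d]x_\eta[m]=[m]x_{\bar\eta}[d]x_1.\tag{1}$$

Put $y=x_{\bar\eta}x_1$. Define $\theta$ on $S_1,S_2,S_3,S_4$ by sending $u\in U$ to
$$x_\eta^{-1}[u]x_\eta,\qquad [u],\qquad x_1^{-1}[u]x_1,\qquad y^{-1}[u]y,$$
respectively. By (1), the image of $c_1(d)c_2(d)c_3(d)c_4(d)$ is $x_\eta^{-1}x_1^{-1}y$ for every $d$. Hence $\theta$ extends to a homomorphism $E_q\to\mathcal D^\times/\mathcal K^\times$.

*Step 2.* Fix $u\in U\setminus\{1\}$. For $\xi\neq0$, put
$$z_\xi=x_{-\xi}\,x_{u\xi}=(1-\xi\bar\xi\bar u\,t)+(u-1)\xi F.$$
Modulo $\mathcal K^\times$, this is $x_\xi^{-1}[u]x_\xi[u]^{-1}$. So $z_\eta$ represents an element of $\theta(V)$. Likewise, $z_w=[w]z_1[w]^{-1}$ represents an element of $\theta(H)$ for every $w\in U$.

The reduced norm of $z_\xi$ is $(1-\xi\bar\xi t)^2$. Its reduced trace is $2-\xi\bar\xi(u+\bar u)t$, which at the zero of the norm takes the value $(1-u)(1-\bar u)\neq0$. Thus $\operatorname{trace}^2/\operatorname{norm}$ is transcendental over $\mathbb F_q$. The ratio of the eigenvalues of $z_\xi$ is therefore not a root of unity, and no positive power of $z_\xi$ is central.

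*Step 3.* Suppose that $V$ is separable, and let $w\in U$. By Lemma 4.3, suitable powers $z_\eta^a$ and $z_w^b$ commute up to a scalar. Taking norms shows that this scalar is $\pm1$, so $z_\eta^{2a}$ and $z_w^b$ commute.

The centraliser of a non-central element of $\mathcal D$ is the quadratic field it generates. Hence
$$\mathcal K(z_\eta)=\mathcal K(z_\eta^{2a})=\mathcal K(z_w^b)=\mathcal K(z_w).$$
This field contains $z_w-z_1=(w-1)(u-1)F$ for every $w\in U$. The elements $w-1$ span $\mathbb F_{q^2}$ over $\mathbb F_q$, because an affine line meets $U$ in at most two points. So the field contains $\mathbb F_{q^2}F$. But $F$ and $\xi F$ do not commute for $\xi\notin\mathbb F_q$, a contradiction. $\square$

**Corollary 4.5.** *The double $E_q*_VE_q$ is not residually finite.*

*Proof.* Choose $g\in E_q\setminus V$ which lies in $VN$ for every normal subgroup $N$ of finite index. Let $\iota_1,\iota_2$ be the two inclusions of $E_q$ into the double. Then $\iota_1(g)\neq\iota_2(g)$.

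If $\pi$ is a homomorphism from the double to a finite group, then $\pi\iota_1$ and $\pi\iota_2$ agree on $V$ and on $\ker(\pi\iota_1)\cap\ker(\pi\iota_2)$. Hence they agree on $g$. $\square$

### 4.3 Singer squares of large order

**Proposition 4.6.** *Let $\Theta\le\operatorname{Aut}(T_1)\times\operatorname{Aut}(T_2)$ be a torsion-free uniform lattice in a product of locally finite trees. For all sufficiently large $n$, it embeds into the group of a Singer square of order $n$.*

*Proof.* Subdivide both trees barycentrically. The quotient $Z=\Theta\backslash(T_1\times T_2)$ is then a finite square complex with complete bipartite links. Its vertices have four types, occurring once on each square.

Let $M$ be the number of its edges, and let $n\geq M^2$. Give the horizontal edges distinct labels $\alpha(e)$ in $\{0,1,\dots,M-1\}$. Give the vertical edges distinct labels in $\{0,M,\dots,(M-1)M\}$. Regard all labels as elements of $\mathbb Z/n$.

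Identify the squares of $Z$ with a subset of an $n$-element set $J$. If a square $f$ has sides $e,e'$ of the types of $e_{i-1},e_i$, put
$$c_i(f)=\alpha(e)-\alpha(e').$$
A square is determined by two adjacent sides, so $c_i$ is injective. Extend it to a bijection $J\to\mathbb Z/n$.

Map $Z$ to the resulting Singer square according to types, sending $f$ to the square with the same index. For a vertex $x$ of type $i$, put $\varphi(x\leftarrow e)=\alpha(e)$ for each edge $e$ at $x$. For each square $f$ at $x$, let $\varphi(x\leftarrow f)$ be the label of its side of type $e_{i-1}$. This defines a morphism of complexes of groups, by the definition of $c_i$.

The morphism embeds each link as a complete bipartite subgraph of $K_{n,n}$. It is therefore a local isometry, and Lemma 3.2 applies. $\square$

## 5 Arithmetic lattices with Singer vertices

Fix a finite extension $K$ of $\mathbb Q_p$ with residue field $\mathbb F_q$, and put $n=q+1$. Let $X$ be the building of the split group $G_2(K)$, and let $T$ be the tree of $\mathrm{SL}_2(K)$. We call a vertex of $X$ a *digon vertex* if its link is $K_{n,n}$.

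**Goal.** Find a uniform lattice in $X$ whose quotient contains a grid of Singer vertices.

### 5.1 A product of trees in the classical building

Let $\zeta$ be a primitive $n$-th root of unity. The field $K(\zeta)$ is the unramified quadratic extension of $K$, and its Frobenius sends $\zeta$ to $\zeta^{-1}$. So $K$ contains $\mathbb Q(\zeta+\zeta^{-1})$. By Krasner's lemma and weak approximation, this field has a totally real finite extension $k$ which is dense in $K$. Write $K=k_{\mathfrak p}$ and $L=k(\zeta)$.

Consider the quaternion algebra
$$D=L\oplus L\iota,\qquad \iota^2=-1,\qquad \iota\lambda=\bar\lambda\iota,$$
where the bar now denotes conjugation over $k$. Let $N$ be its reduced norm. The algebra is totally definite. It splits over $K$, because units are norms from an unramified extension. Thus $D^\times$ acts on $T$.

The element $a=1+\zeta$ is a unit at $\mathfrak p$ and satisfies $a/\bar a=\zeta$. It has order $n$ modulo $k^\times$. It fixes the vertex $u\in T$ given by the ring of integers of $K(\zeta)$. The neighbours of $u$ correspond to $\mathbb F_{q^2}^\times/\mathbb F_q^\times$, and $a$ maps to a generator of this group. Hence $a$ permutes them in a single cycle.

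Let $\mathbb O=D\oplus D\omega$ be the octonion algebra obtained by Cayley–Dickson doubling with $\omega^2=-1$. Its automorphism group $G$ is a $k$-group of type $G_2$, compact at all infinite places and split over $K$. By [SpV00, Section 2.1], the automorphisms of $\mathbb O$ preserving $D$ are exactly the maps
$$\Psi(x,y):\ z+z'\omega\longmapsto xzx^{-1}+(yz'x^{-1})\omega,\qquad x,y\in D^\times,\ N(x)=N(y).$$
The pair $(x,y)$ is unique up to a common scalar. The same holds over every extension field of $k$.

**Lemma 5.1.** *There are a convex subcomplex $P=T\times T$ of $X$ and an element $g\in D^\times$ with the following properties.*

- *The maps $\Phi(x,y)=\Psi(x,gyg^{-1})$ act on $P$ factor by factor.*
- *The product of two edges is a rectangle made of chambers.*
- *The point $(u,u)$ is a digon vertex.*

*Proof.* Over $K$, the group $\Psi(\mathrm{SL}_2\times\mathrm{SL}_2)$ is split of rank two. It is therefore generated by the root groups of two orthogonal pairs of roots $\pm\alpha,\pm\beta$ of $G$. The translates of the corresponding apartment under this subgroup form an equivariant copy of its building $T\times T$, see [BT72, 7.6]. This copy is convex, since any two of its points lie in one of those apartments. Its rectangles are cut out by the walls belonging to $\alpha$ and $\beta$.

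Choose simple roots $\alpha$ (short) and $\delta$ (long) such that $\beta=3\alpha+2\delta$. At the point where $\alpha=0$ and $\delta=\frac12$, the only roots with integral values are $\pm\alpha,\pm\beta$. So some vertex of $T\times T$ is a digon vertex.

Applying $\Psi(x,x)$ for a suitable $x\in\mathrm{GL}_2(K)$, we may assume that this vertex is $(u,u')$. As $D^\times$ is dense in $\mathrm{GL}_2(K)$, we have $u'=gu$ for some $g\in D^\times$. Reparametrise the second factor by $g$. $\square$

### 5.2 A tree lattice

Let $\mathcal O$ consist of the elements of $k$ that are integral at all finite places other than $\mathfrak p$. Let $\mathcal O_L$ be its integral closure in $L$. The order $R=\mathcal O_L\oplus\mathcal O_L\iota$ is normalised by $a$, since $a\iota a^{-1}=\zeta\iota$. Put
$$\Lambda=\{x\in R:N(x)=1\},\qquad M=R\oplus (gR)\omega,\qquad \Gamma_0=\{\gamma\in G(k):\gamma M=M\}.$$
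The group $\Gamma_0$ contains $\Phi(\Lambda\times\Lambda)$ and $\Phi(a,a)$.

We use two standard facts, see [PR94, Theorems 5.7 and 7.12]. By compactness at the infinite places, $\Lambda$ and $\Gamma_0$ are cocompact lattices in $\mathrm{SL}_2(K)$ and $G(K)$. By strong approximation, $\Lambda$ is dense in the norm-one group of the completion $R_{\mathfrak l}$, for every prime $\mathfrak l$ of $\mathcal O$.

Let $\mathfrak l$ be a prime of large norm, not dividing $2np$. Then the congruence subgroup $\Lambda(\mathfrak l)$ is torsion-free and acts freely on $T$. Inside $\mathrm{PGL}_2(K)$, consider
$$\hat\Lambda=\Lambda(\mathfrak l)\rtimes\langle a\rangle,\qquad \chi:\hat\Lambda\to\mathbb Z/n,$$
where $\chi$ has kernel $\Lambda(\mathfrak l)$ and $\chi(a)=1$. This group acts on $T$ without inversions.

We call a vertex *marked* if it equals $\gamma u$ for some $\gamma\in\Lambda$ whose class in $\Lambda/\Lambda(\mathfrak l)$ is fixed under conjugation by $a$. The set of marked vertices is $\hat\Lambda$-invariant. By Lemma 5.1, every pair of marked vertices is a digon vertex of $X$.

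**Lemma 5.2.** *The stabiliser in $\hat\Lambda$ of a marked vertex acts regularly on its neighbours, and $\chi$ maps it isomorphically onto $\mathbb Z/n$. The number of $\hat\Lambda$-orbits of marked vertices tends to infinity with the norm of $\mathfrak l$.*

*Proof.* Every vertex stabiliser injects into $\mathbb Z/n$. The stabiliser of a marked vertex $\gamma u$ contains $\gamma a\gamma^{-1}\in\Lambda(\mathfrak l)a$. This proves the first claim. It also shows that $\hat\Lambda$ and $\Lambda(\mathfrak l)$ have the same orbits on marked vertices.

The norm-one elements of $(\mathcal O_L)_{\mathfrak l}$ commute with $a$. Their reductions modulo $\mathfrak l$ form a group of order $|\mathcal O/\mathfrak l|\pm1$, which lies in $\Lambda/\Lambda(\mathfrak l)$ by strong approximation. There are hence at least $(|\mathcal O/\mathfrak l|-1)/|\Lambda_u|$ orbits of marked vertices. $\square$

### 5.3 Separating the product of trees

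Put
$$\Delta=\Phi\bigl(\Lambda(\mathfrak l)\times\Lambda(\mathfrak l)\bigr)\,\langle\Phi(a,a)\rangle\ \cong\ \{(x,y)\in\hat\Lambda\times\hat\Lambda:\chi(x)=\chi(y)\}.$$
This subgroup of $\Gamma_0$ acts cocompactly on $P$. It is not Zariski dense in $G$, so it has infinite index in $\Gamma_0$.

**Lemma 5.3.** *The group $\Delta$ is separable in $\Gamma_0$.*

*Proof.* It suffices to show that its finite-index subgroup $\Phi(\Lambda(\mathfrak l)\times\Lambda(\mathfrak l))$ is closed in the congruence topology defined by $M$. Let $\gamma\in\Gamma_0$ lie in the closure.

By compactness, at every finite place $v\neq\mathfrak p$ we have $\gamma=\Phi(x_v,y_v)$ for norm-one elements $x_v,y_v\in R_v$. At $v=\mathfrak l$, both may be taken congruent to $1$. In particular, $\gamma$ preserves $D$, so $\gamma=\Phi(x,y)$ with $x,y\in D^\times$.

There are scalars $s_v\in k_v^\times$ with $(x,y)=s_v(x_v,y_v)$. Thus $N(x)=s_v^2$ is a square in almost all completions of $k$, and hence in $k$. After rescaling, $N(x)=1$ and all $s_v$ are $\pm1$. It follows that $x,y\in\Lambda$. After a common change of sign, $s_{\mathfrak l}=1$, and so $x,y\in\Lambda(\mathfrak l)$. $\square$

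We now apply Scott's argument from [Sco78].

**Proposition 5.4.** *There are subgroups $\Delta\leq\Gamma\leq\Gamma_0$ of arbitrarily large finite index in $\Gamma_0$ such that $\gamma P\cap P=\emptyset$ for all $\gamma\in\Gamma\setminus\Delta$.*

*Proof.* The group $\Gamma_0$ acts properly on $X$, and $\Delta$ acts cocompactly on $P$. The elements $\gamma\in\Gamma_0$ with $\gamma P\cap P\neq\emptyset$ therefore form finitely many double cosets $\Delta\gamma_i\Delta$. By Lemma 5.3, some subgroup of finite index contains $\Delta$ and omits all $\gamma_i\notin\Delta$. Since $\Delta$ is separable and has infinite index, the index of this subgroup can be made arbitrarily large. $\square$

For such a group $\Gamma$, points of $P$ have the same stabilisers in $\Gamma$ as in $\Delta$. They are $\Gamma$-equivalent only if they are $\Delta$-equivalent. By Lemma 5.2, every pair of marked vertices therefore projects to a Singer vertex of $\Gamma\backslash\!\backslash X$.

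## 6 Lattices in buildings of type $\tilde G_2$

We keep the notation of Section 5.

### 6.1 The general construction

**Theorem 6.1.** *Let $r\geq1$ Singer squares of order $q+1$ and a radius $\rho>0$ be given. There is a building $X^c$ of type $\tilde G_2$ and order $q$ with a uniform lattice $\Gamma^c$ such that*

1. *the doubles of all $r$ Singer squares embed into $\Gamma^c$;*
2. *some open ball of radius $\rho$ in $X^c$ is isomorphic to the ball of radius $\rho$ about a special vertex of $X$.*

*Proof.* Choose $\mathfrak l$ such that there are at least $3r$ orbits of marked vertices, and let $\Gamma$ be as in Proposition 5.4.

*Step 1: Tripods.* By Lemma 5.2, marked vertices have valency one in the finite graph $\hat\Lambda\backslash T$. Lift a maximal tree of this graph to $T$, and choose $r$ disjoint triples of marked vertices in the lift, one for each Singer square.

Let $u_0,u_1,u_2$ be one of these triples. Its convex hull is a tripod $\tau$ with endpoints $u_0,u_1,u_2$, which contains no other marked vertex. Put $I=[u_0,u_1]$.

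Let $W$ be the union of the $\Gamma$-orbits of the points
$$(u_i,u_j),\qquad i\in\{0,1,2\},\quad j\in\{0,1\},$$
taken over all $r$ triples. The $3r$ chosen vertices lie in distinct $\hat\Lambda$-orbits. So $W$ projects to $6r$ distinct Singer vertices of $\Gamma\backslash\!\backslash X$.

*Step 2: A convex subcomplex for each triple.* Let $C_i$ be the stabiliser of $u_i$ in $\hat\Lambda$. Regard $\tau$ as a tree of groups with the groups $C_i$ at its endpoints and trivial groups elsewhere. Its Bass–Serre tree maps to $T$. This map is locally injective, since $C_i$ permutes the neighbours of $u_i$ freely. Hence it is injective.

It follows that $A'=\langle C_0,C_1,C_2\rangle$ is the free product of the $C_i$. It acts on the subtree $T'=A'\tau$ with strict fundamental domain $\tau$. Similarly, $A''=C_0*C_1$ acts on $T''=A''I$ with strict fundamental domain $I$. Put
$$Q=T'\times T'',\qquad \Sigma=\{(x,y)\in A'\times A'':\chi(x)=\chi(y)\}\leq\Delta .$$
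Then $Q$ is a convex subcomplex of $X$ on which $\Sigma$ acts cocompactly.

By Proposition 5.4, both coordinates of a point $w\in Q\cap W$ are marked. They are therefore translates of endpoints of $\tau$ and $I$. At such vertices, $T'$ and $T''$ contain all $n$ edges of $T$, and $A'$ and $A''$ contain the full stabilisers in $\hat\Lambda$. Thus $Q$ contains the star of $w$, and $\Sigma_w=\Delta_w=\Gamma_w$. The hypotheses of Proposition 3.6 are satisfied.

*Step 3: The quotient.* For $x\in A'$, $y\in A''$ and $(s,t)\in\tau\times I$, send the point $(xs,yt)$ to $(\chi(x)-\chi(y),s,t)$. This identifies $\Sigma\backslash Q$ with
$$B=(\mathbb Z/n\times\tau\times I)/\sim,$$
where the first coordinate is forgotten whenever $s$ or $t$ is an endpoint.

The local groups are trivial except at the six corners $(u_i,u_j)$. At each corner, there is exactly one triangle in each of the $n$ sheets. We identify the set of sheets with the index set $J$ of the given Singer square.

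For $i\in\{1,2\}$, let $B_i\subseteq B$ be the part lying over $[u_0,u_i]\times I$. It consists of $n$ triangulated rectangles with a common boundary. Name its corners
$$v_1=(u_0,u_0),\qquad v_2=(u_0,u_1),\qquad v_3=(u_i,u_1),\qquad v_4=(u_i,u_0).$$

*Step 4: The surgery.* Give these corners the groups and twist elements of the Singer square. The prescriptions for $B_1$ and $B_2$ agree at their common corners $v_1,v_2$. Since all $6r$ corners have distinct images in $\Gamma\backslash X$, this defines a surgery along $W$. By Proposition 3.5, it yields a uniform lattice $\Gamma^c$ in a building $X^c$ of type $\tilde G_2$ and order $q$.

Each $B_i$ is now, up to the lengths of its sides, a subdivision of the Singer square. So it has fundamental group $E$. The intersection $B_1\cap B_2$ consists of $n$ rectangles sharing only three sides. Each rectangle has a free side, so the fundamental group of the intersection is $S_1*S_2$. Its image in each copy of $E$ is $V$.

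The Seifert–van Kampen theorem gives $\Sigma^c\cong E*_VE$. By Proposition 3.6, this group embeds into $\Gamma^c$, which proves the first claim.

*Step 5: A classical ball.* For a special vertex $x\in X$, let $Q_x$ be the fixed-point set of the pointwise stabiliser in $G(K)$ of the ball of radius $\rho$ about $x$. This is a convex subcomplex containing the ball. It is bounded, because an open subgroup of $G(K)$ lies in no proper parabolic subgroup. Its diameter $d$ does not depend on $x$.

The number of $\Gamma$-orbits of vertices within distance $d$ of $W$ is bounded independently of $\Gamma$. The number of orbits of special vertices tends to infinity with $[\Gamma_0:\Gamma]$. If this index is large enough, some $Q_x$ is therefore disjoint from $W$.

By Proposition 3.6, applied with the trivial group, $Q_x$ embeds isometrically into $X^c$. Corresponding links in $X$ and $X^c$ have the same finite size, so the embedding is an open map on the open ball. The image of this ball is open and closed in the corresponding ball of $X^c$, and hence equals it. $\square$

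### 6.2 Simple lattices

We need two results from the literature.

**Theorem 6.2 (Lécureux–Witzel, Theorem A in [LW26]).** *In a uniform lattice in a thick, locally finite, irreducible affine building of dimension two, every non-trivial normal subgroup has finite index.*

**Theorem 6.3 (Kramer–Weiss, Theorem III in [KW14]).** *Two thick irreducible affine buildings of dimension at least two which are quasi-isometric are isomorphic.*

**Theorem 6.4.** *For every prime power $q\geq 3$, there are infinitely many pairwise non-isomorphic exotic buildings of type $\tilde G_2$ and order $q$ which admit a simple uniform lattice. These lattices are pairwise not quasi-isometric.*

*Proof.* For each positive integer $\rho$, apply Theorem 6.1 to the Singer square of Section 4.2. We obtain a building $X_\rho$ and a uniform lattice $\Gamma_\rho$. By Corollary 4.5, the intersection $\Gamma_\rho^\infty$ of all finite-index subgroups of $\Gamma_\rho$ is non-trivial.

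By Theorem 6.2, the subgroup $\Gamma_\rho^\infty$ has finite index. It is thus a uniform lattice without proper subgroups of finite index. A second application of Theorem 6.2 shows that it is simple.

The automorphism group of a classical building of type $\tilde G_2$ has a linear normal subgroup whose quotient embeds into the automorphism group of a local field [Tit74, 5.8–5.10]. The latter group is profinite. If $X_\rho$ were classical, $\Gamma_\rho^\infty$ would therefore be a finitely generated, infinite, simple linear group. This contradicts Malcev's theorem that finitely generated linear groups are residually finite. So $X_\rho$ is exotic.

Suppose that one building $Y$ were isomorphic to $X_\rho$ for infinitely many $\rho$. It has finitely many orbits of vertices. Hence arbitrarily large balls about one of its vertices would be isomorphic to balls about a special vertex of $X$. By local finiteness and König's lemma, $Y$ would be isomorphic to $X$, which we have just excluded.

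The $X_\rho$ thus fall into infinitely many isomorphism classes. A uniform lattice is quasi-isometric to its building, so the last claim follows from Theorem 6.3. $\square$

**Theorem 6.5.** *Let $\Theta\leq \operatorname{Aut}(T_1)\times\operatorname{Aut}(T_2)$ be a torsion-free uniform lattice in a product of two locally finite trees. For every sufficiently large prime power $q$, the group $\Theta$ embeds into a virtually simple uniform lattice in a building of type $\tilde G_2$ and order $q$.*

*Proof.* Apply Theorem 6.1 to two Singer squares, the one from Proposition 4.6 and the one from Section 4.2. The resulting lattice contains $\Theta$ and is not residually finite. It is virtually simple by the argument in the previous proof. $\square$

## 7 Open problems

**Order two.** Section 4.2 needs an element of $\mathbb F_q$ other than $0$ and $1$. Moreover, every permutation of $\mathbb Z/3$ is affine, so surgery at Singer vertices of order three changes nothing. We do not know whether a $\tilde G_2$-building of order two admits a simple uniform lattice.

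**Torsion.** The lattices $\Gamma^c$ contain elements of finite order, and we have not determined whether their simple subgroups of finite index do. Is there a torsion-free simple uniform lattice of type $\tilde G_2$?

**Fewer vertices.** Our argument changes the twist elements at six vertices. Can a surgery at a single vertex already destroy residual finiteness?
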